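\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\A}{\mathbf A}
\newcommand{\Hu}{\mathscr H}
\newcommand{\Sy}{\mathfrak S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\rH}{\mathrm H}
\newcommand{\full}{\mathrm{full}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\step}[1]{\medskip\noindent$\rhd$ \emph{#1}}

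\begin{document}

\title{On the irreducibility of Hurwitz spaces in the wild case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Y$ be a smooth proper curve over an algebraically closed field of characteristic $p$, and let $d\ge2$ be an integer which is either prime to $p$ or equal to $p$. Consider the moduli space of covers of $Y$ of degree $d$, with monodromy group $\Sy_d$ and with prescribed ramification indices, tame or wild, over finitely many points. We prove that it is irreducible as soon as the genus of the covers exceeds an explicit bound independent of $p$. In particular, in prime degree and large genus, all the fibres of the Hurwitz stack over $\ZZ$ are irreducible.
\end{abstract}

\section{Introduction}

This article is concerned with the irreducible components of Hurwitz spaces in small characteristic. Over the complex numbers the question is well understood. The space of simply branched covers of $\PP^1$ of given degree and genus is irreducible by the work of Clebsch and Hurwitz. The same holds for covers with full monodromy group of an arbitrary curve (Gabai and Kazez \cite{GK}, Graber, Harris and Starr \cite{GHS}), and one can allow special fibres when there are enough simple branch points (see \cite{Kluitmann}, \cite{Kanev}, \cite{KK}). Fulton \cite{Fulton} transported the theorem of Clebsch and Hurwitz to characteristic $p>d$, where $d$ is the degree. Admissible covers (\cite{HM}, \cite{Wewers}) do the same for the other statements.

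The case $p\le d$ remained open for a long time. For simply branched covers of $\PP^1$ it was settled recently by Christ, He and Tyomkin \cite{CHT}, by means of tropical curves on toric surfaces. As far as we know, the literature contains no result in general degree for an arbitrary base curve or for arbitrary special fibres.

The difficulty is that many covers have bad reduction, even when their branch points are general. For instance $\PP^1$ has $(3^{r-2}-1)/2$ simple triple covers with $r$ given general branch points in characteristic $0$, and only $(3^{r/2-1}-1)/2$ in characteristic $3$. The stack $\Hu_{g,g',d}$ of separable covers of degree $d$ between curves of genus $g$ and $g'$ is smooth over $\ZZ$, but its compactifications contain inseparable maps \cite{AO}. When $g'\ge2$ these may form families of larger dimension than the Hurwitz space itself. Zariski's connectedness theorem then says little, because two components of separable covers could be joined through inseparable ones. Compactifications which control the inseparable maps by differential data were constructed in degree $p$ by Maugeais \cite{Maugeais} and by Hippold \cite{Hippold}. Nothing of this kind is available in general degree.

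Our result is the following (theorem \ref{Main}). Let $Y$ be a smooth proper connected curve of genus $g'$ over an algebraically closed field of characteristic $p$. Fix points $y_1,\dots,y_s$ of $Y$ and partitions $\mu_1,\dots,\mu_s$ of $d\ge2$, having $w$ parts altogether. Put
\begin{equation}\label{Constants}
\begin{gathered}
r=2g-2-d(2g'-2)-(sd-w),\\
e=d(2g'+s),\qquad m_0=2^dd(e+2),\qquad r_0=d^3m_0^2 .
\end{gathered}
\end{equation}
\emph{Suppose that $p\nmid d$ or $p=d$, and that $r\ge r_0$. Then the space of covers of $Y$ of degree $d$ and genus $g$, with monodromy group $\Sy_d$ and ramification indices $\mu_i$ above $y_i$, is irreducible of dimension $r$.}

The curve and the points are arbitrary, the prime $2$ is allowed, and the parts of the $\mu_i$ may be divisible by $p$. As a consequence, for $s=0$ the components of the space of all separable covers are classified by \'etale covers of $Y$, as they are over $\CC$. When $d$ is prime there is no condition on the characteristic, and all the geometric fibres of $\Hu_{g,g',d}$ over $\ZZ$ are irreducible for large $g$.

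Two restrictions should be noted. We do not treat the case where $d$ is a proper multiple of $p$ (see remark \ref{Remaining}), and we have not tried to make the bound $r_0$ small.

The proof does not describe the inseparable limits. It shows that they do not affect connectedness. We compactify by means of spectral curves; the passage from Hurwitz spaces to Severi varieties is also the starting point of \cite{Bujokas} and \cite{CHT}. Under our hypothesis on $p$, the inseparable limits are reducible outside a subset of large codimension. The main point is then that the local cohomology of the nearby cycles along the reducible locus has no part of weight zero in low degrees. (This part can be thought of as the cohomology of a Berkovich space, cf.\ \cite{Berkovich}.) Indeed a non-zero class would give, after marking many fibres of the cover, a class of low degree with coefficients in a tensor product of standard representations of $\Sy_d$. A topological argument shows that no such class exists in characteristic $0$.

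\smallskip

The article is organised as follows. The second section defines the spaces of covers and gives their elementary properties.

\smallskip

The third section takes place over $\CC$ and proves the vanishing theorem just mentioned. Much finer results on the homology of complex Hurwitz spaces are known \cite{LL}, but we do not need them.

\smallskip

In the fourth section we construct a model in mixed characteristic, bound the dimensions of its strata, and describe it in codimension one along the locus of irreducible curves.

\smallskip

The fifth section studies the nearby cycles along the locus of reducible curves. It is the core of the article.

\smallskip

The sixth section deduces the irreducibility theorem and its corollaries. An appendix states the facts about nearby cycles that we use.

\medskip

\noindent{\bf Notation and convention:} The notation \eqref{Constants} is kept throughout. We write $\mu_i=(\mu_{ij})_j$, $\Sigma=\{y_1,\dots,y_s\}$ and $Y^\circ=Y\setminus\Sigma$. The space of ordered $m$-tuples of distinct points of $R$ is denoted by $C_m(R)$, and $C_m=C_m(Y^\circ)$. The entries of a point of $C_m$ are called \emph{marks}.

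From the fourth section on, $\cO$ is the ring of Witt vectors of a finite field of characteristic $p$, $K$ is its fraction field, and $\Lambda=\QQ_\ell$ with $\ell\ne p$. The fibres of an $\cO$-scheme $T$ are denoted by $T_\eta$ and $T_0$. \'Etale cohomology is always taken over an algebraic closure of the ground field. We fix a lifting of Frobenius to $\mathrm{Gal}(\bar K/K)$, so that the nearby cycles $R\Psi$ are complexes on schemes over a finite field. For a vector space $E$ with an action of Frobenius, $E^\fin$ is the sum of the generalised eigenspaces whose eigenvalues are roots of unity. The functor $E\mapsto E^\fin$ is exact.

\section{Basic properties of the spaces of covers}

In this section $Y$ is a smooth proper curve over some base, with geometrically connected fibres of genus $g'$, and the $y_i$ are disjoint sections.

\begin{definition}[Hurwitz stack]
We denote by $\Hu_{g,\mu}(Y)$ the stack classifying the following data:
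\begin{enumerate}
\item a smooth proper curve $X$ with geometrically connected fibres of genus $g$;
\item a finite morphism $f:X\to Y$ of degree $d$ which is separable in each fibre;
\item disjoint sections $x_{ij}$ of $X$ such that $f^*y_i=\sum_j\mu_{ij}x_{ij}$ for all $i$.
\end{enumerate}
We denote by $\Hu^\full_{g,\mu}(Y)$ the substack where the geometric monodromy group is $\Sy_d$.
\end{definition}

These are Deligne--Mumford stacks of finite type. The second is open in the first, since the monodromy group is constructible and can only decrease under specialisation. No tameness is assumed.

\begin{lemma}\label{Smooth}
The stack $\Hu_{g,\mu}(Y)$ is smooth of relative dimension $r$. In a geometric fibre, the general member of any component has ramification indices $(2,1,\dots,1)$ above each of its branch points in $Y^\circ$.
\end{lemma}

\begin{proof}
The deformations are governed by the complex $T_X(-\sum x_{ij})\to f^*(T_Y(-\Sigma))$. As $f$ is separable this map is injective, and its cokernel is a torsion sheaf of length $r$. This gives the first assertion. Apply it with one more point $y$, carrying a partition with at most $d-2$ parts. Letting $y$ vary, we see that the covers which have such a fibre form a family of dimension at most $(r-2)+1$.
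\end{proof}

We shall use several times the following standard fact. Let $f:X\to Y$ be finite, flat and generically \'etale. Since \'etale covers deform uniquely, deforming $(X,f)$ amounts to deforming independently the formal germs of $f$ at the points where it is not \'etale.

\begin{lemma}\label{NonEmpty}
Over an algebraically closed field, $\Hu^\full_{g,\mu}(Y)$ is not empty if $r\ge r_0$.
\end{lemma}

\begin{proof}
Add to $\Sigma$ three points with the partitions $(d)$, $(d-1,1)$ and $(2,1,\dots,1)$. Let $M$ be an invertible sheaf of degree $2g'+2s+6$. By Riemann--Roch there is a polynomial $P=x^d+P_1x^{d-1}+\dots+P_d$, with $P_k\in\rH^0(Y,M^k)$, such that at each of the $s+3$ points
\[P\equiv\prod_j\big((x-c_j)^{\mu_{ij}}-z\big)\pmod{z^2},\]
where $z$ is a uniformiser and the $c_j$ are distinct constants. Locally $P$ is then a product of translated Eisenstein polynomials. The three added points show that $P$ is irreducible and separable, and that its Galois group is doubly transitive and contains a transposition. Hence this group is $\Sy_d$.

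The invariant $r$ of the resulting cover is at most the degree $d(d-1)\deg M$ of the discriminant of $P$, so it is at most $r_0$. Finally, the genus can be increased by one by identifying two points of an \'etale fibre over $Y^\circ$ and smoothing the node.
\end{proof}

\section{A vanishing theorem over the complex numbers}

In this section the ground field is $\CC$ and we use the classical topology. Let $H\subset\Hu^\full_{g,\mu}(Y)$ be the locus of covers which are simply branched over $Y^\circ$. It is a covering space (in the orbifold sense if $d=2$) of the space of unordered $r$-tuples of distinct points of $Y^\circ$.

For a cover or a family of covers $f$, put $\cL=f_*\QQ/\QQ$. This is a direct summand of $f_*\QQ$. On $H\times C_m$, let $\cL_m$ be the tensor product of the inverse images of $\cL$ by the $m$ marks. The purpose of the section is to prove the following theorem.

\begin{theorem}\label{Vanishing}
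Let $m\ge1$ and suppose that $r\ge d^3m^2$. Then $H$ is connected, and the projection $q:H\times C_m\to C_m$ satisfies $R^iq_*\cL_m=0$ for $i<m$.
\end{theorem}

Given a branched cover of a surface, we say that a closed disc of this surface is \emph{full} if its inverse image is connected. The next lemma is classical in substance; the argument goes back to Conway and Parker (cf.\ \cite{FV}, \cite{GHS}).

\begin{lemma}\label{Discs}
Suppose that $r\ge d^3k$ with $k\ge1$. Then every cover in $H$ admits $k$ disjoint full discs in $Y^\circ$, and $H$ is connected.
\end{lemma}

\begin{proof}
Choose a graph $\Gamma\subset Y$ made of a base point, $2g'$ loops and $s$ arcs ending at the $y_i$, whose complement is an open disc containing the simple branch points. The cover is described by a permutation for each loop, a permutation with labelled cycles for each arc, and transpositions $\tau_1,\dots,\tau_r$. The product of the latter is determined by the data on $\Gamma$.

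Some transposition $\tau$ occurs more than $2(d-1)k$ times. By braid moves we bring its occurrences together and form $(d-1)k$ pairs $(\tau,\tau)$, leaving at least one $\tau$ aside. Enclose each pair in a small disc. The monodromy around such a disc is trivial, and the cover outside these discs still has monodromy group $\Sy_d$. Carrying one of the discs along a loop conjugates the pair by the monodromy of the loop and changes nothing else. We can thus give the pairs arbitrary values. If we take $k$ times the sequence $(1\,2),(2\,3),\dots,(d-1\ d)$, we obtain $k$ disjoint full discs. Their existence is invariant under isotopy, so the first assertion follows.

Now push a simple branch point with monodromy $\tau$ across an edge of $\Gamma$, near the base point. If the edge is a loop, its permutation is multiplied by $\tau$. If it is an arc, its labelled permutation is conjugated by $\tau$. The other edges are not affected. By the previous paragraph $\tau$ can be chosen freely each time, so we can reach any given data on $\Gamma$. Without changing these data we can then arrange that the $\tau_j$ generate $\Sy_d$. By \cite{Kluitmann}, Theorem 1, the braid group acts transitively on the $r$-tuples of transpositions which generate $\Sy_d$ and have a given product. Hence $H$ is connected.
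\end{proof}

We first prove a vanishing statement in which the cover is fixed and the marks move.

\begin{proposition}\label{MovingMarks}
Let $R$ be a connected oriented surface of finite type, with a finite branched cover which admits $m(m+1)/2$ disjoint full discs. Then for every local system $\cG$ on $C_m(R)$ we have
\[\rH^i\big(C_m(R),\cL^{\boxtimes m}\otimes\cG\big)=0\quad\text{for }i<m .\]
\end{proposition}

\begin{proof}
We argue by induction on $m$, the case $m=0$ being empty. Denote the marks by $v_1,\dots,v_m$ and the branch locus by $B$. The induction hypothesis applies to the complement of any point of $R$.

\step{The cohomology vanishes below degree $m-1$.}
The local cohomology of $\cL$ at a point $b\in B$ is concentrated in degree $2$. The subset $\{v_1=b\}$ is a copy of $C_{m-1}(R\setminus b)$, so by induction the local cohomology along it vanishes in degrees $\le m$. We may therefore restrict to $v_1\notin B$.

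The projection $v_1$ is then a locally trivial fibration over $R\setminus B$, compatibly with the coefficients. Its fibre $C_{m-1}(R\setminus v)$ has no cohomology below degree $m-1$. Hence the same is true of the total space, and a class $\zeta$ of degree $m-1$ is determined by its restriction to one fibre.

\step{The class $\zeta$ is zero.}
Take $v$ outside $B$ and outside the discs. Choose $m$ of the discs and join them to $v$ by arcs which meet only at $v$ and avoid the other discs. Let $T_1,\dots,T_m$ be the contractible sets formed by a disc and its arc. Each of the marks $v_2,\dots,v_m$ lies in at most one $T_k$, so the open sets $O_k=C_{m-1}(R\setminus T_k)$ cover the fibre over $v$.

Any intersection of some of the $O_k$ is the configuration space of a connected surface which still has $m(m-1)/2$ disjoint full discs. It has no cohomology below degree $m-1$. By Mayer--Vietoris it is thus enough to show that $\zeta$ vanishes on each $\{v\}\times O_k$.

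This restriction factors through $T_k\times O_k\subset C_m(R)$, where $\cG$ comes from $O_k$. By the K\"unneth formula and the induction hypothesis, the cohomology of this product in degree $m-1$ is
\[\rH^0(T_k,\cL)\otimes\rH^{m-1}\big(O_k,\cL^{\boxtimes(m-1)}\otimes\cG\big).\]
It is zero because the inverse image of $T_k$ is connected.
\end{proof}

\begin{proof}[Proof of theorem \ref{Vanishing}]
The connectedness is in lemma \ref{Discs}. The isotopies of $Y$ fixing $\Sigma$ act on the marks and on the covers. They show that the pair $(H\times C_m,\cL_m)$ is locally trivial over each of the two factors. In particular the $R^iq_*\cL_m$ are local systems.

Let $i$ be minimal such that $\cG=R^iq_*\cL_m$ is not zero. The Leray spectral sequence of $q$ gives
\[\rH^i\big(H\times C_m,\cL_m\otimes q^*\cG^\vee\big)=\mathrm{End}(\cG)\ne0 .\]
On the other hand, proposition \ref{MovingMarks} applies to every fibre of the projection to $H$, by lemma \ref{Discs}. So the left hand side is zero if $i<m$.
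\end{proof}

\section{Degeneracy of spectral curves}

From now on $Y$ is a curve over $\cO$, the $y_i$ are disjoint sections, and $r\ge r_0$. We fix an invertible sheaf $M$ on $Y$ whose degree $n$ is sufficiently large in terms of $g$, $g'$, $d$ and $s$, and we put
\[N=r+dn+1-g .\]

\subsection{Construction of the model}

Let $\A=\bigoplus_{k=1}^d\rH^0(Y,M^k)$, viewed as an affine space over $\cO$. Its points are monic polynomials $P$ of degree $d$. Such a polynomial defines a \emph{spectral curve} in the total space of $M$, with $\cO_Y$-algebra $\cE_P=\bigoplus_{k<d}M^{-k}$. Let $\A^\red\subset\A$ be the open subset where this curve is geometrically reduced.

Let $Q$ be the functor classifying the data $(X,f,\varphi,x_{ij})$ of the following kind: $f:X\to Y$ is finite and flat of degree $d$ with $\chi(\cO_X)=1-g$, the $x_{ij}$ are arbitrary sections of $X$, and $\varphi$ is a section of $f^*M$ whose characteristic polynomial $P$ lies in $\A^\red$. This is a simple instance of the branchvarieties of \cite{AK}.

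\begin{lemma}
The functor $Q$ is represented by a scheme which is projective over $\A^\red$.
\end{lemma}

\begin{proof}
As $P$ is square-free, the map $\cE_P\to f_*\cO_X$ is generically bijective in each fibre. Its determinant defines a relative divisor $D$ on $Y$, whose degree $b$ is fixed by $g$ and $n$, and we have $\cE_P\subset f_*\cO_X\subset\cE_P(D)$. Thus the triples $(X,f,\varphi)$ form a closed subscheme of the Quot scheme of $\cE_P(D)/\cE_P$ over $\A^\red\times\mathrm{Sym}^bY$. It is defined by the conditions that the kernel gives a subalgebra and that the determinant has divisor $D$. Then $Q$ is a fibre power of the universal curve.
\end{proof}

At a geometric point of $Q$, the curve $X$ is reduced and is a partial normalisation of the spectral curve. We denote by $\tilde X$ its normalisation and by $\delta$ the length of $\cO_{\tilde X}/\cO_X$. The images in $Y$ of the singular points of $X$ are called the \emph{singular values}. There are at most $\delta$ of them.

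Let $U$ classify the points of $\Hu^\full_{g,\mu}(Y)$ together with a section $\varphi$ of $f^*M$ which does not come from $\rH^0(Y,M)$. This is the complement of a subbundle in a vector bundle, so it is smooth over $\cO$ of relative dimension $N$. Since $\Sy_{d-1}$ is maximal in $\Sy_d$, such a $\varphi$ generates the function field of $X$, and $U$ is a subscheme of $Q$. We define:
\begin{itemize}
\item $S$, the closure of $U$ in $Q$;
\item $V\subset U_\eta$, the dense open subset of covers which are simply branched over $Y^\circ$;
\item $\rho:S\to T$, the proper surjection given by $(P,D)$ onto its image $T\subset\A^\red\times\mathrm{Sym}^bY$.
\end{itemize}
The divisor $D$ is bounded by the analogous divisor for $\tilde X$, which depends only on $P$. The difference has degree $\delta$ and its support is the set of singular values. Hence $T\to\A^\red$ is finite, and $\delta$ and the singular values depend only on the image by $\rho$. The same is true of the number of irreducible components of $X$. The map $U\to T$ is quasi-finite.

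\subsection{Dimension of the strata}

\begin{proposition}\label{Dimension}
\begin{enumerate}
\item The points of $T_0$ with a given invariant $\delta$ form a set of dimension at most $N-\delta+e$.
\item Let $\bar T$ be the closure in $\A$ of the image of $V$. Then $\bar T_0\setminus\A^\red$ has dimension at most $N-m_0-2$.
\end{enumerate}
\end{proposition}

\begin{proof}
We bound the transcendence degree over $\FF_p$ of a field of definition of $P$.

1. Let $Z_k$ be the components of $\tilde X$, with genus $g_k$ and degree $d_k$ over $Y$. Then $\sum(g_k-1)=g-1-\delta$. The map $Z_k\to Y$ is a power of Frobenius followed by a separable cover of genus $g_k$ and of degree at most $d_k$. By lemma \ref{Smooth}, applied without special points, it is defined over an algebraically closed field of transcendence degree at most $2g_k-2+d_k\max(0,2-2g')$. The section $\varphi$ lies in $\rH^0(\tilde X,f^*M)$, which has dimension $dn-(g-1-\delta)$. The total is at most
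\[g-1-\delta+dn+d\max(0,2-2g').\]
Since $N\ge g-1+dn-d(2g'-2)-sd$, this is at most $N-\delta+e$.

2. A point $P$ of $\bar T_0$ is the specialisation of a point coming from $V$ along a discrete valuation ring. By semistable reduction, every integral component of its spectral curve has geometric genus at most $g$. If $P$ is not square-free, the degrees of its distinct irreducible factors add up to at most $d-1$. The count above, applied to these factors, gives the bound $(d-1)n+c$ with $c$ independent of $n$. This suffices for $n$ large.
\end{proof}

\subsection{The irreducible curves in codimension one}

\begin{proposition}\label{CodimOne}
Suppose that $p\nmid d$ or $p=d$. There is a closed subset $\Delta\subset T_0$ of dimension at most $N-2$ with the following property. If $\xi\in S_0\setminus\rho^{-1}(\Delta)$ corresponds to a geometrically irreducible curve $X$, then the normalisation of $S$ is smooth over $\cO$ above $\xi$.
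\end{proposition}

\begin{proof}
We exclude several loci of irreducible curves whose images in $T_0$ have dimension at most $N-2$. The set $\Delta$ will be the closure of these images.

\step{The inseparable maps.}
If $f$ is inseparable then $p\mid d$, so $d=p$ and $\tilde X$ has genus $g'$. Then $\delta=g-g'\ge r/2-d\ge e+2$, and proposition \ref{Dimension} applies.

\step{The separable maps.}
Let $\tilde w$ and $w'$ be the numbers of points of $\tilde X$ and of $X$ above $\Sigma$. The inverse image of $\Sigma$ in the universal curve is finite and flat over $S$, and over $U$ it is the union of the $x_{ij}$. Hence it is their union everywhere, and $w'\le w$.

By lemma \ref{Smooth}, the covers $\tilde X\to Y$ with given indices over $\Sigma$ depend on $r-2\delta+\tilde w-w$ parameters. The section $\varphi$ takes the same value at points of $\tilde X$ which are identified in $X$. Over $\Sigma$ this gives $\tilde w-w'$ independent conditions. So the dimension is at most
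\[(r-2\delta+\tilde w-w)+(dn+1-g+\delta)-(\tilde w-w')=N-\delta-(w-w').\]
If $\delta=1$ and the singular point is a cusp above $\Sigma$, there is one more condition on $\varphi$.

Only two cases remain. Either $X$ is smooth, or $\delta=1$ and the $x_{ij}$ are distinct. In the second case the singular point is a node or a cusp, and it is a node if it lies above $\Sigma$.

\step{Reduction to local models.}
Consider the points $x$ of $X$ which lie above $\Sigma$ or at which $f$ is not \'etale. Attach to $x$ the pair formed by the formal germ of $X$ and the Cartier divisor $f^*\Sigma$, which may be empty. The forgetful map from the deformations of $(X,f,\varphi)$ to the deformations of these pairs is formally smooth. Indeed, the germ of $f$ is given by one function. This function can be lifted freely if $f(x)\notin\Sigma$, and it can be lifted to an equation of the deformed divisor if $f(x)\in\Sigma$. The section $\varphi$ lifts because $\rH^1(X,f^*M)=0$.

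Take a versal deformation of the pair at $x$, and add to it the choice of those sections $x_{ij}$ which pass through $x$. Let $\mathcal N_x$ be the closure of the locus where the curve is smooth, the sections are disjoint and the divisor equals $\sum\mu_{ij}x_{ij}$. Closure commutes with flat base change, and full monodromy is an open condition. So, up to formally smooth morphisms, the completion of $S$ at $\xi$ is a union of irreducible components of $\prod_x\mathcal N_x$. It is enough to prove that each $\mathcal N_x$ has a smooth normalisation.

\step{The local models.}
If $f(x)\notin\Sigma$, then $\mathcal N_x$ is the base of a versal deformation of a plane germ, which is smooth. If $x$ is a smooth point above $\Sigma$, then $\mathcal N_x$ is the space of the sections, which is smooth.

Suppose finally that $x$ is a node above $\Sigma$, and let $\alpha,\beta$ be the ramification indices of its branches. Exactly one section passes through $x$, and its multiplicity is $\alpha+\beta$. A versal deformation of the pair is given by the curve $uv=\pi$ and the divisor
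\[u^\alpha+\sum_{0\le k<\alpha}a_ku^k+\sum_{0<k<\beta}b_kv^k+\gamma v^\beta=0,\qquad\gamma\text{ invertible}.\]
Let $(u_0,v_0)$ be the section, so that $\pi=u_0v_0$. Where $\pi\ne0$, the condition on the divisor says that its equation is $(u-u_0)^{\alpha+\beta}/u^\beta$. Expanding, we find that $u_0^\alpha=\pm\gamma v_0^\beta$, and that $a_k$ and $b_k$ are fixed integer multiples of $u_0^{\alpha-k}$ and of $\gamma v_0^{\beta-k}$. Hence $\mathcal N_x$ is the hypersurface $u_0^\alpha=\pm\gamma v_0^\beta$ in the coordinates $u_0,v_0,\gamma$.

Write $\alpha=c\alpha'$ and $\beta=c\beta'$ with $\alpha',\beta'$ coprime. The function $\theta=u_0^{\alpha'}/v_0^{\beta'}$ satisfies $\theta^c=\pm\gamma$, so it is a unit on the normalisation. Adjoining it gives the hypersurface $u_0^{\alpha'}=\theta v_0^{\beta'}$. After rescaling $u_0$ and $v_0$ by powers of $\theta$, this is the product of $\GG_m$ and the curve $u_0^{\alpha'}=v_0^{\beta'}$. Its normalisation is $\GG_m\times\mathbb A^1$, whether or not $p$ divides $c$.
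\end{proof}

\section{Nearby cycles along the reducible locus}

No hypothesis on $p$ is made in this section. Let $S_a\subset S_0$, for $1\le a\le d$, be the locus where $X$ has exactly $a$ geometric irreducible components.

The components of the fibres of the universal curve form an \'etale algebraic space over $S_0$, namely the relative $\pi_0$ of the smooth locus (cf.\ \cite{Romagny}). Over a strict henselisation, properness and flatness show that every component of a fibre meets a section of the smooth locus. It follows that $S_{\ge a}$ is closed and that this space is finite \'etale of degree $a$ over $S_a$. Let $F_a$ be the local system of functions on the components modulo constants. It has rank $a-1$ and is attached to the standard representation of $\Sy_a$.

Define $\cL_m$ on $V\times C_m$ as in the third section, now with coefficients in $\Lambda$. Let $j$ be the inclusion of $V\times C_m$ in $(S\times C_m)_\eta$ and put
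\[K_m=R\Psi\,Rj_*\cL_m .\]
This complex on $S_0\times C_m$ is equivariant for the permutations of the marks. For a locally closed subset $\iota:W\to S_0\times C_m$ we write
\[\rH^i[W]=\rH^i(W,\iota^!K_m)^\fin .\]
A closed subset $W'$ of $W$ gives a long exact sequence
\begin{equation}\label{LES}
\cdots\to\rH^i[W']\to\rH^i[W]\to\rH^i[W\setminus W']\to\rH^{i+1}[W']\to\cdots
\end{equation}
The purpose of the section is to prove the following theorem, which concerns $m=0$.

\begin{theorem}\label{Reducible}
We have $\rH^i[S_{\ge2}]=0$ for $i\le1$.
\end{theorem}

The proof uses the complexes $K_m$ for larger $m$, and the following strata. Let $W(a,t,u)$ be the subset of $S_a\times C_{t+u}$ where the first $t$ marks are singular values and the last $u$ are not.

\subsection{Two vanishing statements}

\begin{lemma}\label{Total}
For $m\le m_0$ and $i<m$ we have $\rH^i(S_0\times C_m,K_m)=0$. Moreover $\rH^0(S_0,K_0)$ has dimension $1$.
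\end{lemma}

\begin{proof}
Let $\chi:V\times C_m\to(\A\times C_m)_\eta$ be the natural quasi-finite map, and put $K'=R\Psi R\chi_*\cL_m$. Over $\A^\red$, this complex is the direct image of $K_m$, because $S$ is proper over $\A^\red$.

The sheaf $\cL_m$ is a direct summand of the direct image of $\Lambda$ from an open subset of the $m$-th fibre power of the universal curve over $V$. This variety is smooth of dimension $N+m$, so lemma \ref{AppDepth} applies. With proposition \ref{Dimension}, it shows that the local cohomology of $K'$ along the non-reduced locus vanishes in degrees $\le m_0+1$. In degrees $\le m_0$ we may thus compute the cohomology of $K'$ on the whole of $\A_0\times C_m$.

The complex $R\chi_*\cL_m$ is equivariant for the action of $\GG_m$ which rescales $\varphi$. By theorem \ref{AppCone}, the cohomology of $K'$ is that of $R\Psi Rq_*\cL_m$ on the special fibre of $C_m$, where $q$ is the projection of $V\times C_m$ to $C_m$. Now $V$ is the complement, in a vector bundle over $H$, of a subbundle of codimension $(d-1)n-g+g'$. So in degrees $\le m_0$ the sheaves $R^iq_*\cL_m$ do not change if we replace $V$ by $H$. We conclude by theorem \ref{Vanishing} and the comparison with the classical topology.
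\end{proof}

\begin{lemma}\label{Depth}
We have $\rH^i[W(a,t,u)]=0$ for $i<2t-e$.
\end{lemma}

\begin{proof}
The set $W(a,t,u)$ is the inverse image of a locally closed subset of $T_0\times C_{t+u}$. By proper base change we can compute on this subset. There $\delta\ge t$, and the first $t$ marks have only finitely many possible positions over each point of $T_0$. By proposition \ref{Dimension} its dimension is at most $N-t+e+u$. Lemma \ref{AppDepth}, with total dimension $N+t+u$, gives the result.
\end{proof}

\subsection{The marks which are not singular values}

\begin{lemma}\label{Regular}
Put $W=W(a,t,0)$ and $L=\iota^!K_t$. There is an isomorphism
\[\rH^i[W(a,t,u)]\cong\rH^i\big(W,L\otimes F_a^{\otimes u}\big)^\fin\]
which is equivariant for $\Sy_t\times\Sy_u$.
\end{lemma}

\begin{proof}
Let $E\subset S\times C_{t+u}$ be the open subset where the last $u$ marks are not singular values. For a subset $J$ of these marks, let $E_J\to E$ be the finite morphism classifying a point of $X$ above each mark of $J$. The projection $\pi_J:E_J\to S\times C_t$ is smooth.

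On $V\times C_{t+u}$, consider the tensor product of $\cL_t$ with one factor $f_*\Lambda$ for each mark of $J$. It is the direct image of $\pi_J^*\cL_t$ from $E_J$. The functors $Rj_*$, $R\Psi$ and $\iota^!$ commute with smooth inverse images and finite direct images. Hence the local cohomology along $W(a,t,u)$ attached to this sheaf is
\[\rH^i\big(\pi_J^{-1}W,\pi_J^*L\big).\]
The inclusion $\Lambda\to f_*\Lambda$ is split over $V$. So $\rH^i[W(a,t,u)]$ is obtained by taking this group for $|J|=u$, dividing by the images of the groups with $|J|=u-1$, and applying the functor $\fin$.

The morphism $\pi_J^{-1}W\to W$ factors through the finite \'etale cover $W_J\to W$ which classifies a component of $X$ for each mark of $J$. The fibres over $W_J$ are dense open subsets of products of irreducible curves. By lemma \ref{AppEffective} we get
\[\rH^i\big(\pi_J^{-1}W,\pi_J^*L\big)^\fin=\rH^i(W_J,L)^\fin=\rH^i\big(W,L\otimes(\Lambda\oplus F_a)^{\otimes J}\big)^\fin .\]
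These identifications are given by inverse images, so they are compatible with the inclusions between the sets $J$ and with the permutations of the marks. Passing to the quotient gives the lemma.
\end{proof}

We denote by $[\lambda]$ the irreducible representation of a symmetric group attached to a partition $\lambda$, and by $\mathbb S_\lambda$ the corresponding Schur functor. By Schur--Weyl duality,
\[F_a^{\otimes u}=\bigoplus_\lambda\mathbb S_\lambda F_a\otimes[\lambda],\]
where $\lambda$ runs through the partitions of $u$ with at most $a-1$ rows.

For a given $m$, let $B(a,t)\subset S_a\times C_m$ be the locus where exactly $t$ of the marks are singular values. It is the disjoint union of the translates of $W(a,t,m-t)$, each of which is open and closed in it. Hence
\begin{equation}\label{Induced}
\rH^i[B(a,t)]=\mathrm{Ind}_{\Sy_t\times\Sy_{m-t}}^{\Sy_m}\rH^i[W(a,t,m-t)].
\end{equation}
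The branching rule for the symmetric groups now gives the following.

\begin{corollary}\label{Rows}
If $[\kappa]$ occurs in $\rH^i[B(a,t)]$, then $\kappa$ has at most $t$ boxes outside its first $a-1$ rows.
\end{corollary}

\subsection{Proof of theorem \ref{Reducible}}

Define $i_2=2$ and $i_{a+1}=2i_a+e$, so that $i_a+e=2^{a-2}(e+2)$. We prove by descending induction on $a\ge2$ that
\begin{equation}\label{Claim}
\rH^i[W(a,t,u)]=0\qquad\text{for all $t$, all $u$ and all }i<i_a .
\end{equation}
The theorem follows from the case $t=u=0$ and from \eqref{LES}. There is nothing to prove for $a>d$. Let $2\le a\le d$. The induction hypothesis gives, for every $m$,
\begin{equation}\label{Higher}
\rH^i[S_{>a}\times C_m]=0\qquad\text{for }i<i_{a+1}.
\end{equation}
Suppose that \eqref{Claim} is false for $a$. We are going to contradict lemma \ref{Total}.

\step{Choice of an extremal class.}
Consider the pairs $(i,t)$ such that $i-t<i_a$ and $\rH^i[W(a,t,u)]\ne0$ for some $u$. There is at least one. By lemma \ref{Depth} they satisfy $2t-e\le i<t+i_a$. Hence
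\[t<i_a+e\qquad\text{and}\qquad i\le i_{a+1}-2 .\]
Fix such a pair with $t$ maximal. If $t'>t$ then $(i+1)-t'<i_a$, and therefore
\begin{equation}\label{Maximal}
\rH^{i+1}[W(a,t',u)]=0\qquad\text{for all $t'>t$ and all }u .
\end{equation}

\step{Choice of a representation.}
Take $W$ and $L$ as in lemma \ref{Regular}. Some irreducible representation of $\Sy_a$ defines a local system $F$ such that $\rH^i(W,L\otimes F)^\fin\ne0$. The regular representation of $\Sy_a$ is contained in the $a$-th tensor power of the permutation representation. So there is a partition $\lambda$, with at most $a-1$ rows and at most $a$ boxes, such that
\[\rH^i(W,L\otimes\mathbb S_\lambda F_a)^\fin\ne0 .\]
Let $[\nu]$ be a constituent of this representation of $\Sy_t$.

Let $k$ be the even integer such that $i+e<k\le i+e+2$. Note that $t<k$. Let $\lambda^+$ be obtained by adding $k$ boxes to each of the $a-1$ rows of $\lambda$. The square of $\det F_a$ is trivial, so $\mathbb S_{\lambda^+}F_a\cong\mathbb S_\lambda F_a$. Let $\kappa$ be the partition formed by the rows of $\lambda^+$ followed by those of $\nu$, and let $m$ be its number of boxes. Then
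\[i<m\le d(k+1)\le d(i_{a+1}+e+1)\le m_0 .\]
By lemma \ref{Regular}, $[\nu]\otimes[\lambda^+]$ occurs in $\rH^i[W(a,t,m-t)]$. By the Littlewood--Richardson rule and \eqref{Induced}, $[\kappa]$ occurs in $\rH^i[B(a,t)]$.

\step{The representation $[\kappa]$ occurs in $\rH^i[S_a\times C_m]$.}
Let $B\subset S_a\times C_m$ be the closed subset where at least $t$ marks are singular values. The set $B(a,t)$ is open in $B$. By \eqref{Maximal} and \eqref{LES}, the map $\rH^i[B]\to\rH^i[B(a,t)]$ is surjective, so $[\kappa]$ occurs in $\rH^i[B]$.

The complement of $B$ is the union of the $B(a,t')$ with $t'<t$. As $\kappa$ has exactly $t$ boxes outside its first $a-1$ rows, corollary \ref{Rows} shows that $[\kappa]$ does not occur in the cohomology of this complement. The assertion follows from \eqref{LES}.

\step{The representation $[\kappa]$ occurs in $\rH^i[S_0\times C_m]$.}
We have $i+1<i_{a+1}$, so by \eqref{Higher} the map
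\[\rH^i[S_{\ge a}\times C_m]\to\rH^i[S_a\times C_m]\]
is surjective. Hence $[\kappa]$ occurs in its source.

Now let $1\le a'<a$. The partition $\kappa$ has at least $k$ boxes outside its first $a'-1$ rows. By corollary \ref{Rows}, $[\kappa]$ can occur in the cohomology of $B(a',t')$ only if $t'\ge k$. By lemma \ref{Depth} this can happen only in degrees $\ge2k-e>i$. Thus $[\kappa]$ does not occur in $\rH^{i-1}[(S_0\setminus S_{\ge a})\times C_m]$. By \eqref{LES}, the map
\[\rH^i[S_{\ge a}\times C_m]\to\rH^i[S_0\times C_m]\]
is injective on the $[\kappa]$-isotypic part.

\medskip

We have shown that $\rH^i[S_0\times C_m]\ne0$ with $i<m\le m_0$. This contradicts lemma \ref{Total}. \qed

\section{Irreducible components of the Hurwitz spaces}

We can now prove the main theorem. In this section $Y$ is a smooth proper connected curve of genus $g'$ over an algebraically closed field of characteristic $p\ge0$.

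\begin{theorem}\label{Main}
Let $y_1,\dots,y_s$ be distinct points of $Y$ and let $\mu_1,\dots,\mu_s$ be arbitrary partitions of $d\ge2$. Suppose that $p\nmid d$ or $p=d$, and that $r\ge r_0$. Then $\Hu^\full_{g,\mu}(Y)$ is smooth, non-empty and irreducible of dimension $r$.
\end{theorem}

\begin{proof}
By lemmas \ref{Smooth} and \ref{NonEmpty}, only the irreducibility remains. In characteristic $0$ it follows from lemmas \ref{Smooth} and \ref{Discs}. Suppose that $p>0$. We spread out $(Y,y_i)$ over a scheme of finite type over $\FF_p$. Since geometric irreducibility is a constructible property, it is enough to treat the fibres over closed points. So we may assume that $(Y,y_i)$ is defined over a finite field, over which $Y$ has a rational point. We lift it to $\cO$ and use the preceding sections.

By lemma \ref{Total}, the space $\rH^0[S_0]$ has dimension at most $1$. By theorem \ref{Reducible} it surjects onto $\rH^0[S_1]$. Let $\Delta$ be as in proposition \ref{CodimOne}, and put $S^\circ=S_1\setminus\rho^{-1}(\Delta)$. Lemma \ref{AppDepth}, applied on $T$, gives $\rH^1[S_1\cap\rho^{-1}(\Delta)]=0$. Hence $\rH^0[S^\circ]$ has dimension at most $1$.

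Let $\tilde S\to S$ be the normalisation and let $\tilde S^\circ\subset\tilde S_0$ be the inverse image of $S^\circ$. The variety $V$ is a dense open subset of the normal scheme $\tilde S_\eta$, and $\tilde S$ is smooth over $\cO$ along $\tilde S^\circ$. Therefore
\[\rH^0(S^\circ,K_0)=\rH^0(\tilde S^\circ,\Lambda).\]
Frobenius acts on this space by permuting the geometric connected components, so it is equal to $\rH^0[S^\circ]$. Thus the smooth scheme $\tilde S^\circ$ has at most one geometric component, and the same is true of $S^\circ$.

Finally, $U_0$ is open in $S_1$, it has pure dimension $N$, and it is quasi-finite over $T_0$. So $U_0\cap S^\circ$ is dense in $U_0$, and $U_0$ is geometrically irreducible. It surjects onto the special fibre of $\Hu^\full_{g,\mu}(Y)$.
\end{proof}

In the two corollaries we take $s=0$, so that $r=2g-2-d(2g'-2)$.

\begin{corollary}\label{Components}
Suppose that $p\nmid d$ or $p=d$, and that $r\ge r_0$. Then the irreducible components of the stack of all separable covers of $Y$ of degree $d$ and genus $g$ are in bijection with the isomorphism classes of connected \'etale covers $Y'\to Y$ whose degree divides $d$ and is less than $d$. The bijection attaches to a component the maximal \'etale subcover of its general member.
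\end{corollary}

\begin{proof}
Let $Y'\to Y$ be such a cover, of degree $d'$. For the covers of $Y'$ of degree $d/d'$ and genus $g$, the invariant $r$ is the same and $e$ is not larger. So theorem \ref{Main} applies to them. Composition with $Y'\to Y$ is a quasi-finite map between stacks of dimension $r$. Hence the covers of $Y'$ with full monodromy are dense in one component. They are ramified and have no intermediate cover over $Y'$, so $Y'$ is their maximal \'etale subcover over $Y$.

Conversely, by lemma \ref{Smooth} each inertia group of the general member $X$ of a component is generated by a transposition. The normal subgroup generated by the inertia groups is thus the product of the symmetric groups on its orbits. These orbits define an \'etale subcover $Y'\ne X$, over which $X$ has full monodromy.
\end{proof}

\begin{corollary}
Let $d$ be a prime number and suppose that $r\ge r_0$. Then every geometric fibre of $\Hu_{g,g',d}\to\operatorname{Spec}\ZZ$ is irreducible.
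\end{corollary}

\begin{proof}
The hypothesis on $p$ always holds. The morphism from $\Hu_{g,g',d}$ to the stack of smooth curves of genus $g'$ is smooth by lemma \ref{Smooth}, and its geometric fibres are irreducible by corollary \ref{Components}. The stack of curves is irreducible in every characteristic \cite{DM}.
\end{proof}

\begin{remark}\label{Remaining}
The hypothesis on $p$ is used only in the first step of the proof of proposition \ref{CodimOne}. If $d$ is a proper multiple of $p$, there are inseparable maps of degree $d$ whose source is smooth, irreducible and of genus $g$. Theorem \ref{Reducible} says nothing about them, and we do not know whether theorem \ref{Main} holds in this case.
\end{remark}

\appendix
\section{Some results about nearby cycles}

All schemes in this appendix are separated and of finite type.

\begin{lemma}\label{AppDepth}
Let $T$ be an $\cO$-scheme, $Z$ a smooth $K$-variety of pure dimension $N$ and $\chi:Z\to T_\eta$ a quasi-finite morphism. Let $\iota:W\to T_0$ be a locally closed subset. Then
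\[\rH^i(W,\iota^!R\Psi R\chi_*\Lambda)=0\qquad\text{for }i<N-\dim W .\]
\end{lemma}

\begin{proof}
The complex $\Lambda[N]$ is perverse. The functors $R\chi_*$ and $\iota^!$ are left exact for the perverse $t$-structure (\cite{BBD}, 2.2.5), and $R\Psi$ is exact (\cite{Illusie}, \S4). A complex in ${}^pD^{\ge0}(W)$ has no cohomology in degrees $<-\dim W$ (\cite{BBD}, 4.2.4).
\end{proof}

\begin{theorem}[Richarz]\label{AppCone}
Let $\GG_m$ act linearly with positive weights on an affine space $\A$ over $\cO$. Let $C$ be an $\cO$-scheme and $q:\A\times C\to C$ the projection. Then $R\Psi Rq_*L\cong Rq_*R\Psi L$ for every $\GG_m$-equivariant constructible complex $L$ on $(\A\times C)_\eta$.
\end{theorem}

\begin{proof}
This is the commutation of hyperbolic localisation with nearby cycles (\cite{Richarz}, corollary to Theorem B). For the inverse action the repeller is the whole space, and the localisation functor is $Rq_*$.
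\end{proof}

Let $W$ be a scheme over a finite field. We say that a complex on $W$ is \emph{effective} if, after a finite extension of the field, it can be obtained by shifts, cones and direct summands from the complexes $Rh_*\Lambda$, where $h:Z\to W$ is a morphism with $Z$ smooth over the field. Using projective spaces, we see that this class contains the $Rh_*\Lambda(-c)$ for $c\ge0$.

\begin{lemma}\label{AppEffective}
\begin{enumerate}
\item Effective complexes are stable under direct images, smooth inverse images, and $\iota^!$ for an immersion $\iota$.
\item Let $T$ be an $\cO$-scheme, $Z$ a smooth $K$-variety and $\chi:Z\to T_\eta$ a morphism. Then $R\Psi R\chi_*\Lambda$ is effective.
\item Let $L$ be effective on $W$, and let $\pi:E\to W$ be smooth and surjective with geometrically connected fibres. Then $\rH^i(W,L)^\fin\to\rH^i(E,\pi^*L)^\fin$ is an isomorphism for all $i$.
\end{enumerate}
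\end{lemma}

\begin{proof}
1. The case of direct images is clear, and that of smooth inverse images follows from smooth base change. For $\iota^!$, base change reduces us to the constant sheaf on a smooth variety. We then stratify the subset by smooth subvarieties and use purity.

2. We may extend $K$ and assume that $Z$ is geometrically connected. Compactify $Z$ over $T$ and apply \cite{deJong}, Theorem 6.5. After a further extension of $K$ we get a strictly semistable scheme $Z'$, proper over $T$, in which the inverse image $Z''$ of $Z$ is the complement of the special fibre and of a horizontal divisor, the two together having strict normal crossings. The morphism $Z''\to Z$ is an alteration of smooth varieties. By the trace map, $\Lambda$ is a direct summand of the direct image of $\Lambda$. So it is enough to treat $R\Psi Rj_*\Lambda$ for $j:Z''\to Z'_\eta$.

The sheaf $R^cj_*\Lambda$ is a sum of sheaves $\Lambda(-c)$ on intersections of horizontal components, and these intersections are strictly semistable. On a strictly semistable scheme, $R^c\Psi\Lambda$ has a finite resolution by sums of sheaves $\Lambda(-c)$ on intersections of components of the special fibre (\cite{Saito}, \S1). These intersections are smooth, which proves the assertion.

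3. We may assume that $L=Rh_*\Lambda$ with $h:Z\to W$ and $Z$ smooth. The map is then induced by $Z\times_WE\to Z$, a morphism of smooth varieties which is bijective on geometric connected components. This settles $i=0$. For $i>0$ both sides are zero, because $\rH^i$ of a smooth variety has weights $\ge i$ (\cite{Deligne}, 3.3.5).
\end{proof}

\end{document}
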